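\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\on}{\operatorname}
\nc{\ZZ}{{\mathbb Z}}
\nc{\NN}{{\mathbb N}}
\nc{\CC}{{\mathbb C}}
\nc{\cO}{{\mathcal O}}
\nc{\cK}{{\mathcal K}}
\nc{\cD}{{\mathcal D}}
\nc{\Gr}{{\mathcal G}_G}
\nc{\bA}{{\mathbf A}}
\nc{\bB}{{\mathbf B}}
\nc{\bC}{{\mathbf C}}
\nc{\bW}{{\mathbf W}}
\nc{\bb}{{\mathbf b}}
\nc{\alp}{\alpha}
\nc{\av}{\alpha^{\vee}}
\nc{\gv}{\gamma^{\vee}}
\nc{\rx}{\rho_X^{\vee}}
\nc{\rg}{\rho_G^{\vee}}
\nc{\eps}{\varepsilon}
\nc{\lam}{\lambda}
\nc{\Lam}{\Lambda}
\nc{\la}{\langle}
\nc{\ra}{\rangle}
\nc{\ol}{\overline}
\nc{\ord}{\on{ord}}
\nc{\codim}{\on{codim}}
\nc{\ch}{\on{ch}}
\nc{\Hom}{\on{Hom}}

\begin{document}

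\title{Crystals via loop spaces of spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a complex connected reductive group with Langlands dual
$G^\vee$, and put $\cK=\CC((t))$, $\cO=\CC[[t]]$. Braverman and Gaitsgory
(cf. \cite{BG}) obtained the highest weight crystals of $G^\vee$ by
intersecting $G(\cO)$-orbits with semi-infinite orbits in the affine
Grassmannian. The crystal $\bB(\infty)$ has a similar construction
(cf. \cite{BFG}), and Sakellaridis and Wang (cf. \cite{SW}) attached a
crystal to affine spherical varieties whose dual group is all of $G^\vee$.
In general the dual group $G_X^\vee$ of a spherical variety $X$ is smaller
(cf. \cite{GN}, \cite{SV}, \cite{KS}).

We extend the main theorem of \cite{BG} to the loop space of every
spherical variety $X=G/H$ on which a maximal unipotent subgroup acts
generically freely, with no condition on $G_X^\vee$. This is exactly the
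range in which the underlying dimension estimate holds. To each dominant
weight $\theta$ of $G_X^\vee$ we attach a highest weight crystal
$\bB^X(\theta)$, which is usually infinite and not normal. We show that
this family is closed under tensor product with the crystals of $G^\vee$,
compute its characters, and determine the crystals combinatorially in terms
of the spherical roots. As a consequence we get a uniform positive rule for
branching from $G^\vee$ to $G_X^\vee$. The two extreme cases, where
$G_X^\vee$ is $G^\vee$ or a torus, give back $\bB(\lam)$ and $\bB(\infty)$.
\end{abstract}
\maketitle

\section{Basic results about crystals}

\ssec{Notation}
Fix a Borel subgroup $B=TN$ of $G$, with Weyl group $W$. As in \cite{BG},
$\Lam_G\supset\Lam_G^+$ are the coweights and the dominant coweights, the
$\alp_i$ ($i\in I$) are the simple \emph{coroots} and the $\av_i$ are the
simple \emph{roots}. The half-sums of the positive coroots and roots are
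$\rho_G$ and $\rg$. The irreducible $G^\vee$-module of highest weight
$\lam$ is $V(\lam)$. For $i\in I$ we have the parabolic subgroup
$P_i\supset B$ of semisimple rank one and the root homomorphism
$\iota_i:SL(2)\to P_i$. The bottom row of a matrix $p\in SL(2)$ will always
be written $(c,d)$.

\ssec{Definition}\label{def}
Let $\Lam$ be a lattice with a homomorphism $\Lam_G\to\Lam$, which we omit
from the notation. Assume that some rational linear form on $\Lam$ equals
$1$ on every $\alp_i$. A \emph{crystal with weights in $\Lam$} is a set
$\bB$ with maps $wt:\bB\to\Lam$ and $e_i,f_i:\bB\to\bB\cup\{0\}$ such that

A) for $\bb,\bb'\in\bB$ the equalities $\bb'=e_i\bb$ and $\bb=f_i\bb'$ are
equivalent, and they imply $wt(\bb')=wt(\bb)+\alp_i$;

B) the numbers $\eps_i(\bb)=\max\{n\mid e_i^n\bb\ne0\}$ are finite.

The roots $\av_i$ need not be defined on $\Lam$, so no functions $\phi_i$
are included. Put $e_i^{\max}\bb=e_i^{\eps_i(\bb)}\bb$. The fibers of
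$e_i^{\max}$ are the \emph{$i$-strings}. Since the elements of a string
have distinct weights, \emph{a bijection of crystals which preserves $wt$
and commutes with all $e_i^{\max}$ is an isomorphism}.

We call $\bB$ a \emph{highest weight crystal} if it is generated under the
$f_i$ by one element. Such a crystal has no non-trivial automorphisms. The
\emph{depth} of an element is the number of operators $f_i$ needed to reach
it. We write $\ch\bB=\sum_{\bb}e^{wt(\bb)}$.

\ssec{Tensor products}
Let $\bB^G(\lam)$ be the crystal of $V(\lam)$, with highest element
$\bb_\lam$ and with $\phi_i=\eps_i+\la wt,\av_i\ra$. For any crystal $\bB$
the usual rule (cf. \cite{K1}) defines a crystal $\bB^G(\lam)\otimes\bB$.
Weights add. The operator $e_i$ acts on the first factor of
$\bb_1\otimes\bb_2$ if $\phi_i(\bb_1)\ge\eps_i(\bb_2)$, and $f_i$ does so
if $\phi_i(\bb_1)>\eps_i(\bb_2)$; otherwise they act on the second factor.
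(The order of the factors is opposite to that in \cite{BG}.) One has
\begin{equation}\label{epsten}
\eps_i(\bb_1\otimes\bb_2)=
\max\{\eps_i(\bb_1),\ \eps_i(\bb_2)-\la wt(\bb_1),\av_i\ra\}.
\end{equation}

\ssec{The affine Grassmannian}
Let $\Gr=G(\cK)/G(\cO)$. Denote by $\Gr^\lam$ the $G(\cO)$-orbit of
$t^\lam$ and by $S^\kappa$ the $N(\cK)$-orbit of $t^\kappa$. Then
$\dim\Gr^\lam=\la\lam,2\rg\ra$, and $S^\kappa\cap\Gr^\lam$ has pure
codimension $\la\lam-\kappa,\rg\ra$ in $\Gr^\lam$ (cf. \cite{MV}). The
following is the result that we are going to extend. We will also use it.

\begin{thm}[cf. \cite{BG}]\label{bg}
The irreducible components of the varieties $S^\kappa\cap\Gr^\lam$, with
weights $\kappa$, form a crystal isomorphic to $\bB^G(\lam)$. In this
crystal $e_i^{\max}\bb$ and $P_i(\cO)\bb$ have the same closure.
\end{thm}

The last sentence restates the definition of the operators in
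\cite[\S3]{BG} (cf. also \cite{BaG}). Let $\tilde\bb$ be the preimage of
$\bb$ in $N(\cK)t^\kappa$. Write its elements as
\begin{equation}\label{bz}
b=u\cdot\iota_i\begin{pmatrix}1&z\\0&1\end{pmatrix}\cdot t^\kappa,
\end{equation}
with $u$ in the unipotent radical of $P_i(\cK)$, and put
$m=\la\kappa,\av_i\ra$. The Cartan decomposition in $PGL(2)$ gives
$\eps_i(\bb)=-\min\{0,m,\ord z\}$ for generic $b$. Since $\tilde\bb$ is
stable under $N(\cO)$ on both sides, $z$ can be changed by any element of
$\cO+t^m\cO$. Hence $\ord z=-\eps_i(\bb)$ for generic $b$.

Define a linear form $\sigma$ on $\ZZ[\Lam_G]$ by
$\sigma(e^{w\rho_G-\rho_G})=(-1)^w$ for $w\in W$, and $\sigma(e^\kappa)=0$
for all other $\kappa$. Let $\on{Iw}\subset G(\cO)$ be the preimage of $B$.
The next lemma rests on the known relation between $\on{Iw}$-orbits and
Demazure modules (cf. \cite{I}).

\begin{lem}\label{dem}
Let $U\subset\Gr^\lam$ be open, non-empty and $\on{Iw}$-stable. Then
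$$\sigma(\ch\{\bb\in\bB^G(\lam)\mid\bb\cap U\ne\emptyset\})=\delta_{\lam,0}.$$
\end{lem}

\begin{proof}
The $\on{Iw}$-orbits are the preimages of the cells $BvP^-/P^-$ under the
projection $\Gr^\lam\to G/P^-$, where $v$ runs over the minimal
representatives of $W/W_\lam$. Let $\bA_v$ be the set of those $\bb$ whose
generic point lies in the orbit of index $v$. The open orbit has index $1$
and lies in $S^\lam$, so $\bA_1=\{\bb_\lam\}$.

Let $v=s_{i_1}\cdots s_{i_n}$ be reduced. By Theorem \ref{bg}, one has
$e_{i_n}^{\max}\cdots e_{i_1}^{\max}\bb=\bb_\lam$ exactly when
$P_{i_n}(\cO)\cdots P_{i_1}(\cO)\bb$ meets the open orbit, i.e. when
$\bb\in\bA_{v'}$ with $v'\le v$. Thus $\bigcup_{v'\le v}\bA_{v'}$ is a
Demazure crystal. By \cite{K2} its character is
$\Delta_{i_1}\cdots\Delta_{i_n}e^\lam$, where
$\Delta_if=(f-e^{-\alp_i}s_if)/(1-e^{-\alp_i})$.
The element $\Delta_if-f$ is invariant under
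$e^\kappa\mapsto e^{s_i\kappa-\alp_i}$, so $\sigma\circ\Delta_i=\sigma$.
It follows that $\sum_{v'\le v}\sigma(\ch\bA_{v'})=\delta_{\lam,0}$ for all
$v$, whence $\sigma(\ch\bA_v)=0$ for $v\ne1$. The set in the lemma is a
union of some of the $\bA_v$, including $\bA_1$.
\end{proof}

\section{Basic results about spherical varieties}

A general reference for this section is \cite[\S\S29--30]{T}.

\ssec{Colors}\label{colors}
Let $X=G/H$ have an open $B$-orbit $X^\circ$. The $B$-stable prime divisors
of $X$ are called \emph{colors}; let $\cD(i)$ be the set of those which are
not $P_i$-stable. We say that $X$ is \emph{tempered} if
$\cD(i)\ne\emptyset$ for all $i$. Equivalently, the stabilizer of $X^\circ$
in $G$ is $B$; equivalently, $N$ acts freely on $X^\circ$.
\emph{We assume that $X$ is tempered.}

We also assume that every color $D$ is the divisor of a function $F_D$.
This is only a normalization. Indeed, after passing to a finite cover of
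$G$, the preimage of $D$ in $G$ has an equation, on which $H$ acts by a
character $\chi_D$. One then multiplies $G$ by a torus and replaces $H$ by
the graph of $(\chi_D)_D$. The $H$-orbits on the flag variety and the
spherical roots do not change.

Let $\Xi$ be the lattice of weights of rational $B$-eigenfunctions
$f_\chi$ on $X$; thus $f_\chi(by)=\chi(b)^{-1}f_\chi(y)$. Put
$\Lam=\Hom(\Xi,\ZZ)$. Let $\omega_D$ be the weight of $F_D$, and define
$\nu_D\in\Lam$ by $\la\nu_D,\chi\ra=\ord_Df_\chi$. Then $f_\chi$ is the
product of $\prod_D F_D^{\la\nu_D,\chi\ra}$ and a $G$-eigenfunction, so
that $\alp_i=\sum_D\la\alp_i,\omega_D\ra\nu_D$ in $\Lam$.

The function $F_D(\iota_i(p)y)$ is a form of degree
$\la\alp_i,\omega_D\ra$ in $(c,d)$. The degree is $0$ if $D\notin\cD(i)$.
According to Luna (cf. \cite{L}), each $i$ is of one of three types:
\begin{itemize}
\item[(U)] $\cD(i)=\{D\}$, of degree $1$; we put $Q_i=F_D^2$ and $\tau_D=1$.
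\item[(T)] $\cD(i)=\{D,D'\}$, both of degree $1$; we put $Q_i=F_DF_{D'}$
and $\tau_D=\tau_{D'}=\frac12$.
\item[(N)] $\cD(i)=\{D\}$, of degree $2$; we put $Q_i=F_D$ and
$\tau_D=\frac12$.
\end{itemize}
Two vertices share a color only if both have type T, or both have type U
and are not adjacent. Hence $\rx:=\sum_D\tau_D\omega_D$ is well defined, and
$$\la\nu_D,\rx\ra=\tau_D,\qquad\la\alp_i,\rx\ra=1.$$

Consider the binary quadratic form $q_{i,y}(c,d)=Q_i(\iota_i(p)y)$. Its
discriminant is a $P_i$-eigenfunction of $y$. It is zero in type U. In
types T and N it is non-zero, since the divisor of $Q_i$ is reduced.
Comparing weights, we get in these two types
\begin{equation}\label{disc}
\on{disc}q_{i,y}=\on{const}\cdot Q_i(y)^2/f_{2\av_i}(y).
\end{equation}

\ssec{The dual group}\label{dual}
Let $\Sigma$ be the set of spherical roots of $X$, scaled to be primitive
in the root lattice. Since $X$ is tempered, the classification of spherical
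roots (cf. \cite{A} and the table in \cite[\S5]{KS}) leaves three
possibilities for $\gv\in\Sigma$. In each case we define $\gamma\in\Lam$
and $s_\gamma\in W$.
\begin{itemize}
\item[(a)] $\gv=\av_i$. This happens exactly when $i$ has type T or N.
Put $\gamma=\alp_i$ and $s_\gamma=s_i$.
\item[(b)] $\gv=\av_i+\av_j$, with $i,j$ not adjacent. Then $\gv\in\Xi$,
and $i,j$ have type U and share their color. Put $\gamma=\alp_i=\alp_j$ and
$s_\gamma=s_is_j$.
\item[(c)] $\gv=\av_i+\av_j$, with $\la\alp_i,\av_j\ra=-1$ and
$\la\alp_j,\av_i\ra=-r$, $r\in\{1,2,3\}$. Then $\gv\in\Xi$ and $i$ has type
U. Put $\gamma=\alp_j+r\alp_i$ and $s_\gamma=s_is_js_i$.
\end{itemize}
The element $s_\gamma$ acts by $\mu\mapsto\mu-\la\mu,\gv\ra\gamma$, and
these reflections generate the little Weyl group $W_X$. Let
$\Lam_X\subset\Lam$ consist of the elements which are integral on $\Sigma$
(so $\Lam_X=\Lam$ if type N does not occur). The \emph{dual group}
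$G_X^\vee$ has weight lattice $\Lam_X$, simple roots $\gamma$ and simple
coroots $\gv$. By \cite{KS} there is a homomorphism $G_X^\vee\to G^\vee$
with finite kernel which induces $\Lam_G\to\Lam_X$ on weights.

Let $\Lam^+$ be the set of elements of $\Lam$ which are non-negative on
$\Sigma$. For $\theta\in\Lam_X^+:=\Lam^+\cap\Lam_X$ let $V_X(\theta)$ be
the corresponding irreducible $G_X^\vee$-module. The dot action of $W_X$ is
given by $s_\gamma\cdot\mu=s_\gamma\mu-\gamma$.

\ssec{Cylinders}
Let $G_n$ be the kernel of $G(\cO)\to G(\cO/t^n)$, and put
$G^\lam=G(\cO)t^\lam G(\cO)$. A \emph{cylinder} is the preimage in $G(\cK)$
of a finite-dimensional constructible subset of some $G(\cK)/G_n$.
Closures, components and generic points are defined by means of this
subset. So is the dimension, from which we subtract $n\dim G$; thus
$\dim G^\lam=\la\lam,2\rg\ra$. Inside $G^\lam$ one may use left quotients
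instead, and codimensions are the same. A non-zero regular function on
$G_\cK$ has a finite generic order on every irreducible cylinder.

\ssec{The loop space}
For $y\in X^\circ(\cK)$ define $wt(y)\in\Lam$ by
$\la wt(y),\chi\ra=-\ord f_\chi(y)$. Let $S_X^\mu$ be the set of points of
weight $\mu$. It is stable under $N(\cK)T(\cO)$, and
$t^\kappa S_X^\mu=S_X^{\kappa+\mu}$. The \emph{type} of $y\in X(\cK)$ is
the value of $wt(ky)$ for generic $k\in G(\cO)$. The next theorem holds for
all spherical homogeneous spaces.

\begin{thm}[cf. \cite{LV}, \cite{GN}]\label{lv}
The type defines a bijection $G(\cO)\backslash X(\cK)\simeq\Lam^+$.
\end{thm}

We denote the orbit of type $\theta$ by $X^\theta$. Let $A$ be the quotient
of $T$ with character lattice $\Xi$.

\begin{lem}\label{open}
There is a $B$-equivariant isomorphism $X^\circ\simeq N\times A$ under
which $X^\eta\cap S_X^\eta=N(\cO)\times t^\eta A(\cO)$ for all
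$\eta\in\Lam^+$. This set is $\on{Iw}$-stable.
\end{lem}

\begin{proof}
Let $\ol X$ be a smooth complete toroidal embedding of $X$, and let
$\ol X{}^\circ$ be the complement of the closures of the colors. By the
local structure theorem, $\ol X{}^\circ$ meets every $G$-orbit and is
isomorphic to $N\times\ol A$, where $\ol A$ is a toric variety. Regard
$y\in X(\cK)$ as an arc in $\ol X$. Then $\ord F_D(y)$ is the order of
contact of $y$ with $\ol D$, plus a contribution of the boundary divisors
which is constant on $G(\cO)y$. A generic translate of $y$ lies in
$\ol X{}^\circ(\cO)$. Hence $wt(y)$ equals the type of $y$ if and only if
$y\in\ol X{}^\circ(\cO)$. Both assertions follow.
\end{proof}

\ssec{Levi subgroups}
Let $P\supset B$ be the parabolic subgroup attached to $J\subset I$, with
unipotent radical $N_P$ and Levi quotient $M$. Then
$X_M:=N_P\backslash PX^\circ$ is a tempered spherical homogeneous space of
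$M$ with the same lattice $\Xi$. Its colors are those in
$\bigcup_{i\in J}\cD(i)$, with the same equations. Its spherical roots are
the elements of $\Sigma$ supported in $J$ (cf. \cite{L}, \cite{Kn3}).

\section{The construction of $\bB^X(\theta)$}

Here we formulate the results; Sections 4--7 contain the proofs.

\ssec{The set $\bB^X(\theta)$}
Fix $\theta\in\Lam^+$ and $x\in X^\theta$. We study
$S_X^\mu\cap X^\theta$ through its preimage
$$Y(x)_\mu=\{k\in G(\cO)\mid kx\in S_X^\mu\}.$$
This is a locally closed cylinder, stable under $B(\cO)$ on the left.

\begin{prop}\label{estimate}
Every irreducible component of $Y(x)_\mu$ has codimension at least
$\la\theta-\mu,\rx\ra$ in $G(\cO)$.
\end{prop}

Let $\bB^X(\theta)_\mu$ be the set of closures of the components for which
equality holds, and put $\bB^X(\theta)=\bigsqcup_\mu\bB^X(\theta)_\mu$.

\begin{thm}\label{main}
Let $X$ be a tempered spherical variety and let $\theta\in\Lam_X^+$.
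\begin{enumerate}
\item There is a unique crystal structure on $\bB^X(\theta)$ in which
$\bB^X(\theta)_\mu$ has weight $\mu$ and $e_i^{\max}C=\ol{P_i(\cO)C}$.
\item It is a highest weight crystal of highest weight $\theta$.
\item These crystals form a closed family: for every $\lam\in\Lam_G^+$
there is an embedding
$\bB^X(\lam+\theta)\hookrightarrow\bB^G(\lam)\otimes\bB^X(\theta)$.
\item With the product taken over the positive coroots of $G$, one has
$$\ch\bB^X(\theta)=
\frac{\sum_{w\in W_X}(-1)^we^{w\cdot\theta}}{\prod_{\alp>0}(1-e^{-\alp})},$$
where $(-1)^w$ is the sign character of the reflection group $W_X$.
\end{enumerate}
\end{thm}

By (2), the crystal is independent of $x$ up to a unique isomorphism.

\ssec{Refinement}
For $\lam\in\Lam_G^+$ and $\eta\in\Lam^+$ consider the locally closed
cylinder
$$\Omega^\lam_\eta=\{g\in G^\lam\mid gx\in X^\eta\}.$$
Let $\bC^X(\lam,\theta)_\eta$ be the set of its components of codimension
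$\la\lam+\theta-\eta,\rx\ra$ in $G^\lam$.

\begin{thm}\label{tensor}
Let $\theta\in\Lam_X^+$. Every component of $\Omega^\lam_\eta$ has
codimension at least $\la\lam+\theta-\eta,\rx\ra$, and there is a canonical
isomorphism of crystals
$$\bB^G(\lam)\otimes\bB^X(\theta)\simeq
\bigsqcup_{\eta\in\Lam_X^+}\bC^X(\lam,\theta)_\eta\times\bB^X(\eta).$$
\end{thm}

\begin{cor}\label{branch}
The following three numbers coincide:
\begin{enumerate}
\item the multiplicity of $V_X(\eta)$ in the $G_X^\vee$-module
$V(\lam)\otimes V_X(\theta)$;
\item the cardinality of $\bC^X(\lam,\theta)_\eta$;
\item the number of $C\in\bB^X(\theta)_{\eta-\lam}$ such that
$\eps_i(C)\le\la\lam,\av_i\ra$ for all $i$.
\end{enumerate}
\end{cor}

Indeed, the first two agree by Theorem \ref{main}(4) and the Weyl character
formula. The last two agree because, by \eqref{epsten}, both count the
elements of weight $\eta$ in the tensor product which are killed by all
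$e_i$.

In particular, the single crystal $\bB^X(0)$ governs the restriction of all
$V(\lam)$ to $G_X^\vee$. Finally, we identify our crystals.

\begin{thm}\label{unique}
As an $I$-colored graph, $\bB^X(\theta)$ depends only on the Dynkin diagram
of $G$, the set $\Sigma$ and the integers $\la\theta,\gv\ra$,
$\gv\in\Sigma$.
\end{thm}

The proof gives a combinatorial recursion for this graph.

\ssec{Examples}
If $G_X^\vee=G^\vee$, then $\bB^X(0)$ has one element. So
$\bB^X(\lam)\simeq\bB^G(\lam)$, and Theorems \ref{main} and \ref{tensor}
take the form of the two main theorems of \cite{BG}. If $X=G/N$, then
$\Sigma=\emptyset$ and the graph is that of $\bB(\infty)$
(cf. Sect.~\ref{ranktwo}).

The other cases give different crystals. For $X=SL(3)/SL(2)$ one has
$\bB^X(0)=\NN^2$, where $f_1$ and $f_2$ are the two translations. Thus they
commute, although the vertices are adjacent. For
$X=GL(2n)/GL(n)\times GL(n)$ and $X=SO(2n+1)/GL(n)$, Corollary
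\ref{branch} describes the branching from $GL(2n)$ to $Sp(2n)$ and from
$Sp(2n)$ to $Sp(2\lceil n/2\rceil)\times Sp(2\lfloor n/2\rfloor)$.

\ssec{The hypothesis is necessary}
If $\theta=\eta=0$ and $\lam$ lies in the coroot lattice, the estimate of
Theorem \ref{tensor} reads $\codim\Omega_0^\lam\ge\la\lam,\rg\ra$. This
fails for \emph{every} non-tempered spherical $X$.

To see this, let $P=MN_P\ne B$ be the stabilizer of $X^\circ$. By the local
structure theorem we may assume that $[M,M]\subset H$, and that the
$[M,M]$-module $\mathfrak g/\mathfrak h$ is the sum of $\mathfrak n_P$ and
a trivial module. Let $\alp$ be a coroot of $M$ and $\lam$ its dominant
conjugate. Write $|V|$ for the sum of the positive weights of $\alp$ in
$V$. Then
$\la\lam,2\rg\ra=|\mathfrak g|=|\mathfrak m|+2|\mathfrak n_P|$. The subset
$G(\cO)t^\alp H(\cO)$ of $\Omega_0^\lam$ has dimension $|\mathfrak h|$, so
its codimension is $|\mathfrak n_P|<\la\lam,\rg\ra$.

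\ssec{Relation to earlier work}
Reduction to rank one is the method of \cite{BG}, \cite{BFG} and \cite{SW}.
For $G_X^\vee=G^\vee$, without type N, dimension estimates like Proposition
\ref{estimate} appear in \cite{SW}. The crystal studied there also involves
components next to the extremal dimension, which we do not consider.
Gaitsgory and Nadler \cite{GN} relate convolution on a model of $X(\cK)$ to
restriction to a subgroup of $G^\vee$ defined by Tannakian formalism
(cf. \cite{N} for real groups); the equality of the first two numbers in
Corollary \ref{branch} is a numerical statement of the same kind. Our proof
of Theorem \ref{main}(4) imitates, on the level of components, the use of
Knop's action of $W$ in Sakellaridis's computation of $p$-adic spherical
functions (cf. \cite{S}).

\section{Proof of Theorem \ref{main}(1),(2)}

In this section $\theta$ may be any element of $\Lam^+$. By a \emph{cycle}
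in $G^\lam$ we mean a closed irreducible cylinder $C\subset G^\lam$ which
is stable under $B(\cO)$ on the left. Let $wt(C)$ be the generic value of
$wt(gx)$ on $C$, and put
$$\delta(C)=\codim C-\la\lam+\theta-wt(C),\rx\ra.$$
We begin with $\lam=0$, i.e. with cycles in $G(\cO)$.

\ssec{Rank one}
For a polynomial $q$ over $\cK$ let $\ord q$ be the least order of its
coefficients. For $y\in X^\circ(\cK)$ put
$$\eps_i(y)=\tfrac12\bigl(\ord q_{i,y}(0,1)-\ord q_{i,y}\bigr).$$
Let $y'$ be a generic point of $P_i(\cO)y$. Then
$wt(y')-wt(y)=\sum_{D\in\cD(i)}n_D\nu_D$, where
$n_D=\ord F_D(y)-\ord F_D(y')$. Since
$Q_i=\prod_{D\in\cD(i)}F_D^{2\tau_D}$, we get
\begin{equation}\label{jump}
\la wt(y')-wt(y),\rx\ra=\eps_i(y).
\end{equation}

\begin{prop}\label{rankone}
Let $C'\subset G(\cO)$ be a $P_i(\cO)$-stable cycle. Put $l=\infty$ if $i$
has type U, and $l=\la wt(C'),\av_i\ra$ otherwise. Every cycle $C$ with
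$\ol{P_i(\cO)C}=C'$ satisfies $\delta(C)\ge\delta(C')$. The cycles for
which equality holds form a sequence $C'[n]$, indexed by the integers
$0\le n\le l$, and $wt(C'[n])=wt(C')-n\alp_i$.
\end{prop}

\begin{proof}
The fibers of $B(\cO)\backslash C'\to P_i(\cO)\backslash C'$ are copies of
$\mathbb P^1(\cO)$, with coordinates $(c,d)$. Take the fiber through a
generic $k\in C'$. Divide $q_{i,kx}$ by a scalar to get a primitive form
$q$ over $\cO$. By \eqref{disc} its discriminant has order $2l$. Hence
$$q=u^2-t^{2l}v^2$$
in suitable coordinates $(u,v)$ over $\cO$, where $t^\infty=0$. On the
fiber we have $2\eps_i=\ord q(u,v)$.

Consider the locus $\ord q(u,v)\ge s$. If $s\le2l$, it is the ball
$\ord u\ge s/2$, which is irreducible of codimension $\lceil s/2\rceil$.
If $s>2l$, it is empty for $l\notin\ZZ$. For $l\in\ZZ$ it consists of the
two balls $\ord(u\pm t^lv)\ge s-l$, of codimension $s-l>s/2$.

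Now let $s$ be the generic value of $2\eps_i$ on $C$. Since $C$ dominates
the base, its codimension in $C'$ is at least $s/2$. By \eqref{jump} this
says that $\delta(C)\ge\delta(C')$. Equality forces $s=2n\le 2l$ with
$n\in\ZZ$, and it forces $C$ to meet the generic fiber in the whole ball
$\ord q\ge2n$.

Conversely, these balls are irreducible. So for each integer $0\le n\le l$
they sweep out a unique cycle $C'[n]$ dominating the base. At a generic
point of the ball both factors $u\pm t^lv$ have order $n$. Hence the
generic order of $F_D$ increases by $n\la\alp_i,\omega_D\ra$, and
$wt(C'[n])=wt(C')-n\alp_i$.
\end{proof}

\ssec{End of the proof}
The subgroups $B(\cO)$ and $P_i(\cO)$ generate $G(\cO)$. So any cycle
$C\ne G(\cO)$ is strictly contained in some $\ol{P_i(\cO)C}$. Since
$\delta(G(\cO))=0$, induction on the codimension gives $\delta(C)\ge0$ for
all cycles. The closure of a component of $Y(x)_\mu$ is a cycle, because
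$B(\cO)$ is connected. This proves Proposition \ref{estimate}, and shows
that $\bB^X(\theta)$ is the set of all cycles with $\delta=0$.

If $\delta(C)=0$ and $C'=\ol{P_i(\cO)C}$, then
$0\le\delta(C')\le\delta(C)$. Thus $C'\in\bB^X(\theta)$ and $C=C'[n]$ for a
unique $n$. We put
$$e_iC=C'[n-1],\qquad f_iC=C'[n+1],$$
with the value $0$ when the index is out of range. This proves (1); note
that $\eps_i(C)$ is the generic value of $\eps_i(kx)$ on $C$. An element
killed by all $e_i$ is stable under all $P_i(\cO)$, so it is $G(\cO)$. This
proves (2).

\ssec{Decomposition with respect to a parabolic}
Let $P$, $J$ and $M$ be as in Section 2.

\begin{prop}\label{family}
Let $Z\subset G^\lam$ be a $P(\cO)$-stable cycle of weight $\nu$. Every
cycle $C$ with $\ol{P(\cO)C}=Z$ satisfies $\delta(C)\ge\delta(Z)$. The
cycles for which equality holds are in canonical bijection with
$\bB^{X_M}(\nu)$. This bijection preserves weights and transforms
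$C\mapsto\ol{P_i(\cO)C}$ into $e_i^{\max}$, for $i\in J$.
\end{prop}

\begin{proof}
Consider the fibration $Z\to P(\cO)\backslash Z$. For generic $g\in Z$, the
image $y$ of $gx$ in $X_M(\cK)$ has type $\nu$. In the fiber $P(\cO)g$, the
locus of weight $\mu$ is the preimage of $Y(y)_\mu$ under
$P(\cO)\to M(\cO)$. If it is non-empty, then $\nu-\mu$ is a combination of
the $\nu_D$ for the colors of $X_M$, and on these $\rx$ agrees with
$\rho^\vee_{X_M}$. So Proposition \ref{estimate} for $X_M$ gives the
inequality.

The cycles with $\delta(C)=\delta(Z)$ correspond to the orbits of the
monodromy on the set $\bB^{X_M}(\nu)$ of extremal components in the generic
fiber. (Up to any given depth, this takes place on a finite-dimensional
level.) The monodromy preserves weights and commutes with saturation by
$P_i(\cO)$. An element other than the highest one is determined by its
weight and by some $e_i^{\max}$ of smaller depth. By induction on the
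depth, the monodromy is trivial.
\end{proof}

Taking $\lam=0$, we obtain the following.

\begin{cor}\label{levi}
With respect to the operators indexed by $J$, the crystal $\bB^X(\theta)$
is the disjoint union of the crystals $\bB^{X_M}(wt(C))$, where $C$ runs
over the elements killed by all $e_i$, $i\in J$.
\end{cor}

\section{Proof of Theorem \ref{tensor}}

\ssec{The bijection}
Let $\bW$ be the set of cycles in $G^\lam$ with $\delta=0$. We describe it
in two ways.

By the Iwasawa decomposition, $G^\lam$ is the disjoint union of the sets
$$(G^\lam\cap N(\cK)t^\kappa)\underset{N(\cO)}\times G(\cO).$$
For $g=bk$ in such a set we have $wt(gx)=\kappa+wt(kx)$. Hence the
components of the locus of weight $\kappa+\mu$ in it are the sets
$\tilde\bb\cdot C$, where $\bb\in\bB^G(\lam)$ has weight $\kappa$ and $C$
is a component of $Y(x)_\mu$. The codimension of $\tilde\bb\cdot C$ is
$\la\lam-\kappa,\rg\ra+\codim C$. As $\rg$ and $\rx$ agree on the coroot
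lattice, we get $\delta(\ol{\tilde\bb\cdot C})=\delta(\ol C)$.

The generic point of any cycle lies in one of these loci. Therefore
$\delta\ge0$ for all cycles in $G^\lam$, and
\begin{equation}\label{first}
\bW\simeq\bB^G(\lam)\times\bB^X(\theta).
\end{equation}
In particular, the weights of $\bW$ lie in $\Lam_X$.

The closure of a component of $\Omega^\lam_\eta$ is a $G(\cO)$-stable cycle
of weight $\eta$. This gives the estimate in the theorem, and identifies
$\bC^X(\lam,\theta)_\eta$ with the set of $G(\cO)$-stable elements of $\bW$
of weight $\eta$. By Proposition \ref{family} with $P=G$, the
$G(\cO)$-saturation of an element of $\bW$ is again in $\bW$, and
\begin{equation}\label{second}
\bW\simeq\bigsqcup_\eta\bC^X(\lam,\theta)_\eta\times\bB^X(\eta).
\end{equation}
Under \eqref{second}, saturation by $P_i(\cO)$ corresponds to $e_i^{\max}$.

\ssec{Compatibility with the operators}
By Sect.~\ref{def}, it remains to prove the same for \eqref{first}. Let
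$Z\in\bW$ correspond to $(\bb,C)$, and let $Z'=\ol{P_i(\cO)Z}$ correspond
to $(\bb',C')$.

Projecting to $\Gr^\lam$ and using Theorem \ref{bg}, we get
$\bb'=e_i^{\max}\bb$. For $p\in P_i(\cO)$ and $b\in\tilde\bb$ we can write
$pb=b'p'$, with $b'\in N(\cK)t^{\kappa'}$ and $p'\in P_i(\cO)$. Then
$pbk=b'(p'k)$, so $C$ and $C'$ have the same $P_i(\cO)$-saturation, i.e.
they lie in one $i$-string.

The element $e_i^{\max}(\bb\otimes C)$ has the same two properties. So it
suffices to compare weights. By \eqref{jump}, we must check that the
generic value of $\eps_i(bkx)$ on $Z$ is given by \eqref{epsten}.

Let $y=kx$ with $k\in C$ generic, and factor $q_{i,y}$ over $\ol\cK$ as a
multiple of $(d+z_1c)(d+z_2c)$. We claim that
$$\ord z_1=\ord z_2=-\eps_i(C).$$
For $\eps_i(C)>0$ this was seen at the end of the proof of Proposition
\ref{rankone}. For $\eps_i(C)=0$ the $z_a$ are integral, and they are
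generically units since $C$ is $N(\cO)$-stable.

Write $b$ as in \eqref{bz}. Then $q_{i,by}(c,d)$ is a multiple of
$q_{i,y}(t^mc,zc+d)$. Thus $z_a$ is replaced by $z+t^mz_a$, and
$$\eps_i(by)=\tfrac12\sum_{a=1,2}\max\{0,-\ord(z+t^mz_a)\}.$$
The action of $T$ on $C$ rescales the $z_a$ independently of $z$, so
generically no cancellation occurs. Since $\ord z=-\eps_i(\bb)$, we obtain
$\eps_i(by)=\max\{\eps_i(\bb),\eps_i(C)-m\}$, as required.

This proves Theorem \ref{tensor}. The connected component containing the
product of the two highest elements gives Theorem \ref{main}(3).

\section{Proof of Theorem \ref{main}(4)}

Put $R=\prod_{\alp>0}(1-e^{-\alp})$ and write
$R\cdot\ch\bB^X(\theta)=\sum_{\mu\in\Lam_X}a_\mu e^\mu$. Every $\mu$ is
conjugate under the dot action either to a dominant weight or to a weight
fixed by some $s_\gamma$. So it is enough to prove that
\begin{align}
a_\eta&=\delta_{\eta,\theta}&&\text{for }\eta\in\Lam_X^+,\label{dom}\\
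a_{s_\gamma\cdot\mu}&=-a_\mu&&\text{for }\gv\in\Sigma.\label{skew}
\end{align}

\ssec{Dominant weights}
Fix $\eta\in\Lam_X^+$. For $\kappa\in\Lam_G$ put
\begin{gather*}
E_\kappa=\{g\in N(\cK)t^\kappa G(\cO)\mid gx\in X^\eta\cap S_X^\eta\},\\
d_\kappa=\la\kappa,2\rg\ra-\la\kappa+\theta-\eta,\rx\ra.
\end{gather*}
We count the components of $E_\kappa$ of dimension $d_\kappa$ in two ways.

First write $g=t^\kappa nk$, with $n\in N(\cK)$ and $k\in G(\cO)$. By Lemma
\ref{open}, $g$ lies in $E_\kappa$ if and only if
$$k\in Y(x)_{\eta-\kappa}\quad\text{and}\quad
n\cdot n(k)\in t^{-\kappa}N(\cO)t^\kappa,$$
where $n(k)$ is the $N$-coordinate of $kx$. The entries of $n(k)$ have
bounded poles on $Y(x)_{\eta-\kappa}$, because
$\CC[X^\circ]=\CC[X][1/\prod F_D]$. So $E_\kappa$ is a cylinder, and its
components correspond to the components $C$ of $Y(x)_{\eta-\kappa}$.

Relative to $N(\cO)$, the group $t^{-\kappa}N(\cO)t^\kappa$ has dimension
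$\la\kappa,2\rg\ra$. So do its right cosets, since $N(\cK)$ is a union of
pro-unipotent groups. The component attached to $C$ therefore has dimension
$\la\kappa,2\rg\ra-\codim C=d_\kappa-\delta(\ol C)$. Hence
$\dim E_\kappa\le d_\kappa$, and the number of components of dimension
$d_\kappa$ is $|\bB^X(\theta)_{\eta-\kappa}|$.

Next, $E_\kappa$ is the union of finitely many pieces
$E_\kappa\cap G^\lam$, and such a piece is open in
$\Omega_\eta^\lam\cap N(\cK)t^\kappa G(\cO)$. Let $Z$ be a component of
$\Omega_\eta^\lam$. The map $Z\to\Gr^\lam$ is a $G(\cO)$-homogeneous
bundle. Its fibers are irreducible, since the stabilizers are connected. So
the preimage $Z_\bb$ of an element $\bb\in\bB^G(\lam)$ of weight $\kappa$
is irreducible, of dimension
$$\la\lam,2\rg\ra-\codim Z-\la\lam-\kappa,\rg\ra=d_\kappa-\delta(\ol Z).$$
Let $U_Z\subset\Gr^\lam$ be the image of the dense open subset
$\{g\in Z\mid gx\in S_X^\eta\}$. It is open, and it is $\on{Iw}$-stable by
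Lemma \ref{open}. The set $Z_\bb$ meets $E_\kappa$ exactly when $\bb$ meets
$U_Z$. Therefore
$$|\bB^X(\theta)_{\eta-\kappa}|=\sum_\lam\ \sum_{Z\in\bC^X(\lam,\theta)_\eta}
\#\{\bb\in\bB^G(\lam)\mid wt(\bb)=\kappa,\ \bb\cap U_Z\ne\emptyset\}.$$

Take the alternating sum over $\kappa=w\rho_G-\rho_G$, $w\in W$. The left
side gives $a_\eta$, by the Weyl denominator formula. The right side gives
$|\bC^X(0,\theta)_\eta|=\delta_{\eta,\theta}$, by Lemma \ref{dem}. This
proves \eqref{dom}.

\ssec{Spherical roots of kinds (a) and (b)}
Fix $\gv\in\Sigma$ and call a series \emph{skew} if it satisfies
\eqref{skew} for this root. Put $[\nu]=e^\nu-e^{s_\gamma\cdot\nu}$. Let
$R_\gamma$ be the part of the product $R$ taken over the coroots which
$s_\gamma\in W$ makes negative. The remaining factors are permuted by
$s_\gamma$. So it suffices to show that $R_\gamma\ch\bB^X(\theta)$ is skew.

In case (a), $R_\gamma=1-e^{-\gamma}$. By Proposition \ref{rankone}, an
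$i$-string with top of weight $\nu$ contributes $[\nu]$, and we are done.

In cases (b) and (c) the $i$-strings are infinite. Hence
$$(1-e^{-\alp_i})\ch\bB^X(\theta)=\ch\bB_i,\qquad
\bB_i:=\{C\in\bB^X(\theta)\mid e_iC=0\}.$$
Let $D$ be the color of $i$. Put $F=F_D$, and define $F'$ by
$F(\iota_i(p)y)=cF'(y)+dF(y)$. Note that $F'$ does not vanish identically
on $D$, since $D$ is not $P_i$-stable.

Consider case (b), where $R_\gamma=(1-e^{-\gamma})^2$. The function
$F(\iota_i(p)\iota_j(p')y)$ is a bilinear form in the bottom rows of $p$
and $p'$. Modulo $F$, its determinant is, up to sign, the product of $F'$
and the analogous function for $j$. So the determinant is non-zero, and by
comparing weights it is a multiple of $F^2/f_{\gv}$.

Let $C$ be killed by $e_i$ and $e_j$, and put $m=\la wt(C),\gv\ra$. At a
generic point of $C$, the form is then a multiple of $uu'+t^mvv'$ in
suitable coordinates over $\cO$. A generic point of $f_j^nC$ is obtained by
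taking $(u,v)$ generic, and then $(u',v')$ generic in the ball where the
form has order at least $n$. There the form has order $n$, while the least
order of its coefficients as a form in $(u,v)$ is $\min\{n,m\}$. So
$$\eps_i(f_j^nC)=n-\min\{n,m\}.$$
Since $P_i(\cO)P_j(\cO)=P_j(\cO)P_i(\cO)$, the operator $e_j^{\max}$
preserves $\bB_i$. Hence $\bB_i$ is the disjoint union of the segments
$\{f_j^nC\mid0\le n\le m\}$. Each segment contributes $[wt(C)]$ to
$(1-e^{-\gamma})\ch\bB_i$, which is therefore skew.

\ssec{Spherical roots of kind (c)}
Put $\beta=\gamma-\alp_i$. Then $\la\beta,\gv\ra=\la\alp_i,\gv\ra=1$ and
$$R_\gamma=(1-e^{-\alp_i})(1-e^{-\gamma})(1-e^{-\beta}).$$
The color $D$ is $P_j$-stable. Its open $B$-orbit is
$D^\circ=D\cap P_iX^\circ$; this is the locus in $D$ where $F'$ and all
$F_E$, $E\ne D$, are non-zero.

For $\chi\in\Xi$ let $f'_\chi=f_\chi\cdot(F'/F)^{\la\alp_i,\chi\ra}$. In
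other words, we replace $F$ by $F'$ in the factorization of $f_\chi$. On
$D^\circ$ this is a $B$-eigenfunction of weight $s_i\chi$. Define $wt'(y)$
by $\la wt'(y),\chi\ra=-\ord f'_\chi(y)$. For $C\in\bB^X(\theta)$ we have
$\ord F'\le\ord F$ generically on $C$, by $N(\cO)$-stability. Hence the
generic value of $wt'(kx)$ on $C$ is
$$wt'(C)=wt(e_i^{\max}C).$$

\begin{lem}\label{onD}
For $y\in D^\circ(\cK)$ there are $\nu\in\Lam$ and primitive linear forms
$\ell,\ell'$ over $\cO$ such that $q_{j,y}$ is a multiple of $\ell^2$,
$\ord\det(\ell,\ell')=\la\nu,\gv\ra$, and
$$wt'(\iota_j(p)y)=\nu-\ord\ell(c,d)\cdot\beta-\ord\ell'(c,d)\cdot\alp_i$$
for all $p\in SL(2,\cO)$ with $\ell(c,d)\ell'(c,d)\neq 0$.
\end{lem}

\begin{proof}
We use Knop's action of $W$ on the set of $B$-orbits in $X$
(cf. \cite{Kn1}). Since $X$ is tempered, the stabilizer of $X^\circ$ is
$W_X$. The reflection $s_i$ exchanges $X^\circ$ and $D^\circ$, and
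$s_is_js_i\in W_X$. So $s_j$ fixes $D^\circ$, which is open in
$P_jD^\circ$.

By the definition of the action, the quotient of $P_jD^\circ$ by the
radical of $P_j$ is then a point, or the quotient of $PGL(2)$ by a maximal
torus or by its normalizer. The function $f'_{\gv}$ has weight $\av_j$, so
it descends to this quotient. Only the quotient by a torus carries an
eigenfunction of that weight. It follows that $f'_{\gv}(\iota_j(p)y)$ is a
quadratic form with discriminant in $\CC^\times$, and that
$\iota_j(p)y\in D^\circ$ away from its two zeros. Write this form as
$\zeta\ell\ell'$, with $\zeta\in\cK$ and $\ell,\ell'$ primitive.

The discriminant of $q_{j,y}$ vanishes for $y\in D$. This is clear if $j$
has type U, and otherwise it follows from \eqref{disc}, since
$\la\nu_D,2\av_j\ra=-2$. So we may assume that $q_{j,y}$ is a multiple of
$\ell^2$. The form $F'(\iota_j(p)y)$ has degree $r$, hence it is a multiple
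of $\ell^{r-a}\ell'^{\,a}$ for some $a$. Thus $f'_\chi(\iota_j(p)y)$ is a
multiple of
$$\ell^{\la\alp_j,\chi\ra}\,(\ell^{r-a}\ell'^{\,a})^{\la\alp_i,\chi\ra}.$$
Taking $\chi=\gv$ we find $a=1$. This gives the formula for $wt'$, with
$\nu$ its generic value. Finally $\ord\zeta=-\la\nu,\gv\ra$, and the
discriminant $\zeta^2\det(\ell,\ell')^2$ has order $0$.
\end{proof}

Far down its $i$-string, a cycle is close to $D$, and we can apply the
lemma to it. To make this precise, multiply each $F_E$ by a power of $t$ so
that $F_E(kx)$ has generic order $0$ on $G(\cO)$, and rescale $F'$ along
with $F$. All these functions of $k$ then lie in $\cO[G]$. Call
$\la\theta-\mu,\rx\ra$ the depth of the weight $\mu$. The depth of
$wt'(kx)$ is $\ord F'+\sum_{E\ne D}\tau_E\ord F_E$.

Fix $h\in\NN$, and write $\equiv$ for equality modulo terms of depth $>h$.
For $L\gg h$ let $\bB\la L\ra$ be the set of $C\in\bB^X(\theta)$ on which
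$F$ has generic order $L$. It meets each $i$-string at most once, and it
does meet those whose top has depth at most $h$. So
$$\ch\bB_i\equiv\sum_{C\in\bB\la L\ra}e^{wt'(C)}.$$

Since $F$ is a $P_j$-eigenfunction, $\bB\la L\ra$ is a union of
$j$-strings. Let $C$ be the top of one of them. Put $\nu=wt'(C)$ and
$m=\la\nu,\gv\ra$. As $f_j^nC\subset C$, the depth of $wt'(f_j^nC)$ exceeds
that of $\nu$ by at least $n$. Hence only the indices $n\le h$ matter, and
only the finitely many strings for which $\nu$ has depth at most $h$.

For such a string and generic $k\in C$ we have $\ord F'(kx)\le h$. Put
$$g=\iota_i\begin{pmatrix}1&0\\-F(kx)/F'(kx)&1\end{pmatrix}\in G_{L-h}.$$
Then $y=gkx$ lies in $D^\circ(\cK)$. For $p\in SL(2,\cO)$, the values of
$F'$ and of the $F_E$ at $\iota_j(p)kx$ and at $\iota_j(p)y$ are congruent
modulo $t^{L-h}$. Apply Lemma \ref{onD} to $y$. On the ball
$\ord\ell\ge n$ the generic order of $\ell'$ is
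$\min\{n,\ord\det(\ell,\ell')\}$. So for $n\le h$ the generic orders of
$F'$ and of the $F_E$, $E\neq D$, on this ball are bounded in terms of $h$
alone. For $L\gg h$ they are therefore the same for $kx$ and for $y$. In
the same way, the $j$-string has length $>h$, and $f_j^nC$ meets the fiber
through $k$ in this ball. We conclude that
$$wt'(f_j^nC)=\nu-n\beta-\min\{n,m\}\alp_i\qquad(0\le n\le h).$$

Summing two geometric series, we find
\begin{align*}
&(1-e^{-\gamma})(1-e^{-\beta})\sum_{n\ge0}e^{\nu-n\beta-\min\{n,m\}\alp_i}\\
&\qquad=e^\nu\bigl(1-e^{-(m+1)\gamma}-e^{-\beta}+e^{-\beta-m\gamma}\bigr)
=[\nu]-[\nu-\beta].
\end{align*}
Thus, up to depth $h$, the series $R_\gamma\ch\bB^X(\theta)$ agrees with a
skew polynomial. Since $h$ is arbitrary, it is skew. This proves
\eqref{skew}, and with it Theorem \ref{main}.

\section{Proof of Theorem \ref{unique}}

\ssec{Reduction to rank two}
As for ordinary crystals (cf. \cite{KMN}), everything is decided in rank
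two. Suppose that the graph is known up to depth $h$. The elements of depth
$h+1$ are the non-zero $f_iC$ with $C$ of depth $h$. We have to know when
$f_iC=0$ and when $f_iC=f_jC'$.

Both questions concern the connected components for $J=\{i,j\}$. By
Corollary \ref{levi}, such a component has a unique top $C_0$, which is
reached by applying $e_i$ and $e_j$, and the component is isomorphic to
$\bB^{X_M}(wt(C_0))$. The integers $\la wt(C_0),\gv\ra$ are read off from
any path joining $C_0$ to the highest element. Hence it suffices to treat
the case $|I|\le2$.

\ssec{A normalization}
Let $\ol H$ be the group of elements of the normalizer of $H$ which
preserve every color. By \cite{Kn2}, $G/\ol H$ has a wonderful
compactification; in particular, its weight lattice is rationally spanned
by $\Sigma$.

The construction of the $f_i$ in Proposition \ref{rankone} uses only the
divisors $Q_i(gx)=0$ in the flag variety over $\cK$. These depend only on
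the image of $x$ in $(G/\ol H)(\cK)$. By Theorem \ref{lv}, the graph
therefore depends only on $G/\ol H$ and the integers $\la\theta,\gv\ra$.

So we may enlarge the center of $G$ and assume it to be connected. For
$|I|\le2$ the set $\Sigma$ is part of a basis of the root lattice. Hence we
may also assume that $\theta$ comes from $\Lam_G$.

\ssec{The crystals of rank two}\label{ranktwo}
By Sect.~\ref{dual}, there are three cases. (If $\gv=\av_i+\av_j$ is in
$\Sigma$, the only other possible element is $\av_j$, in types $B_2$ and
$G_2$, since distinct spherical roots make a non-acute angle.)

\smallskip\noindent
\emph{Case 1: $\Sigma=\{\av_j\mid j\in J\}$ for some $J\subset I$.}
We may take $\theta=\lam\in\Lam_G^+$, with $\la\lam,\av_i\ra$ arbitrarily
large for $i\notin J$. The highest element of $\bB^X(0)$ is killed by $f_j$
for $j\in J$. Hence, up to any given depth, the operators on
$\bB^X(\lam)\subset\bB^G(\lam)\otimes\bB^X(0)$ change only the first
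factor. So the graph is the limit of those of $\bB^G(\lam)$ as
$\la\lam,\av_i\ra\to\infty$ for $i\notin J$. For $\Sigma=\emptyset$ this
argument applies in any rank and gives $\bB(\infty)$.

\smallskip\noindent
\emph{Case 2: $\Sigma=\{\gv\}$ in type $A_1\times A_1$ or $A_2$, or
$\Sigma=\{\gv,\av_j\}$ in type $B_2$ or $G_2$, where $\gv=\av_i+\av_j$.}
The module $V_X(\theta)$ occurs in some $V(\lam)$. So $\bB^X(\theta)$ is a
connected component of $\bB^G(\lam)\otimes\bB^X(0)$, and it is enough to
determine $\bB^X(0)$. Put $a=e^{-\alp_i}$ and $b=e^{-\alp_j}$; these are
equal in the first type and independent in the others. By Theorem
\ref{main}(4), $1/\ch\bB^X(0)$ equals, respectively,
$$1-a,\qquad(1-a)(1-b),\qquad(1-a)(1-ab),\qquad(1-a)(1-ab)(1-a^2b).$$
In the first three types an element is determined by its weight. Together
with the lengths of the strings, given by Proposition \ref{rankone}, this
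determines the arrows.

In type $G_2$, the tops of the $i$-strings have character
$1/((1-ab)(1-a^2b))$, and the tops of the $j$-strings have character
$1/((1-a)(1-a^2b))$. Both are multiplicity free. So an element is
determined by $(wt,\eps_i)$, and also by $(wt,\eps_j)$. The graph is thus
determined by the set of triples $(wt,\eps_i,\eps_j)$ which occur.
Corollary \ref{branch} computes this set, by inclusion and exclusion, from
the branching multiplicities for $SL(3)\subset G_2$.

\smallskip\noindent
\emph{Case 3: $\Sigma=\{\av_i+\av_j\}$ in type $B_2$ or $G_2$.}
In each type there is only one tempered wonderful variety with this
spherical root (cf. \cite{A}). So $G/\ol H$ is determined, and the proof of
Theorem \ref{unique} is complete.

The graph in Case 3 can be computed from Case 2. The variety just mentioned
is a boundary divisor in the wonderful variety with spherical roots $\gv$
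and $\av_j$ (cf. \cite{W}), and its sections $Q_i,Q_j$ are obtained by
restriction. An arc in the larger variety with $\la\theta,\av_j\ra=L$
agrees modulo $t^L$ with an arc in this divisor having the same
$\la\theta,\gv\ra$. Up to a given depth, the construction of Proposition
\ref{rankone} depends on $Q_i$ and $Q_j$ only modulo a bounded power of
$t$. Hence the graph in Case 3 is the limit of the graphs of Case 2 as
$L\to\infty$.

\smallskip\noindent
{\it Remark.} The character in Theorem \ref{main}(4) is that of
$U(\mathfrak n^-)\otimes_{U(\mathfrak n_X^-)}V_X(\theta)$, where
$\mathfrak n_X^-\subset\mathfrak n^-$ are the negative nilpotent
subalgebras for $G_X^\vee$ and $G^\vee$. It is natural to expect that
$\bB^X(\theta)$ is the crystal of a distinguished basis of this module. We
do not construct such a basis here.

\end{document}
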